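\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{conj*}{Conjecture}
\newtheorem*{assume*}{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathcal E}
\newcommand{\C}{\mathcal C}
\newcommand{\K}{\mathcal K}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Com}{\mathcal{C}om}
\newcommand{\com}{\mathrm{com}}
\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\ad}{ad}

\title{Strictly Commutative Models for $E_n$ Cochains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

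\begin{abstract}
We find the range of dimensions in which the cochains of a highly connected finite complex are equivalent, as an $E_n$ algebra, to a strictly commutative algebra. For $n\ge 2$ the range is best possible, at every prime and for every connectivity at least $n$. Within the range, the $E_n$ algebra is determined by the underlying associative algebra. In particular, we prove Mandell's conjecture that the $E_n$ cochains of an $n$-connected finite complex become commutative after inverting finitely many primes, and become formal if the complex is rationally formal.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

This article determines how much of the multiplicative structure on the cochains $S^*(X,R)$ of a highly connected space can be made strictly commutative. The cochains form an algebra over the Barratt--Eccles $E_\infty$ operad $\E$, which is filtered by $E_n$ operads $\E_1\subset\E_2\subset\cdots$ \cite{BF}. Over $\Q$ the whole structure has a commutative model. Over $\F_p$ the operation $P^0$ prevents this. At the bottom of the filtration, Anick \cite{Anick} showed that if $X$ is $r$-connected of dimension at most $rp$, and the primes below $p$ are invertible in $R$, then the Adams--Hilton model of $X$ is an enveloping algebra. Dually, the associative algebra $S^*(X,R)$ has a commutative model. Young \cite{Young} developed bar-cobar duality for $E_2$ algebras in order to extend this to $n=2$, and announced such an extension for spaces of high connectivity and low dimension. He also asked what information about $X$ the $E_n$ structure retains.

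The general expectation is due to Mandell \cite{Mandelltalk}; see also the introduction of \cite{FC}.

\begin{conj*}[Mandell]
Let $X$ be an $n$-connected finite complex. After inverting finitely many primes, $S^*(X)$ is equivalent as an $E_n$ algebra to a commutative algebra. If $X$ is rationally formal, this algebra can be taken to be the cohomology ring.
\end{conj*}

Besides Anick's theorem, the closest known results are these. The cochains of an $n$-fold suspension are $E_n$ formal, by work of Berger--Fresse, Mandell and Heuts--Land (see \cite{HL}). Franz \cite{Franz} and Horel \cite{Horel} proved $E_2$ formality for Davis--Januszkiewicz spaces and for algebras with polynomial cohomology on even generators. Flynn-Connolly \cite{FC} and Cirici--Horel \cite{CH} obtained commutative models and formality theorems in different senses, which do not retain the $E_n$ structure.

We prove the conjecture for all $n$, and for $n\ge2$ we find the exact range in which commutative models exist. For integers $1\le n<c$ and a prime $p$, put
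\[
D_n(c,p)=\begin{cases} p(c-n+1)+n-2 & \text{if $n\ge 2$ and $c-n$ is odd,}\\ p(c-n)+n & \text{otherwise.}\end{cases}
\]
The three parts of the main result appear below as Theorems \ref{main}, \ref{unique} and \ref{sharp}.

\begin{thm*}
Let $R$ be a principal ideal domain in which all primes less than $p$ are invertible. Let $X$ and $Y$ be $(c-1)$-connected finite complexes of dimension at most $D_n(c,p)$.
\begin{enumerate}
\item $S^*(X,R)$ is equivalent as an $E_n$ algebra to a commutative algebra that is finitely generated and free over $R$.
\item $S^*(X,R)$ and $S^*(Y,R)$ are equivalent as $E_n$ algebras if and only if they are equivalent as associative algebras.
\item If $n\ge 2$, there is a $(c-1)$-connected finite complex of dimension $D_n(c,p)+1$ whose cochains over $\F_p$ are not equivalent as an $E_n$ algebra to any commutative algebra.
\end{enumerate}
\end{thm*}

Part (2) answers Young's question in this range: the $E_n$ structure carries exactly the information of the associative algebra. For an $n$-connected complex with $n\ge2$, the bound is $\dim X\le 2p+n-2$. Thus a commutative model exists in every dimension below the first one in which $P^1$ can be nonzero.

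Anick's theorem rests on the principle that operations with fewer than $p$ inputs behave as they do over $\Q$. Combined with Fresse's Koszul duality for $E_n$ operads \cite{FresseEn}, this principle gives the bound $p(c-n)+n$. In the $n$-connected case that is only $p+n$, about half of the true range, and in the rest of the range operations with $p$ or more inputs cannot be ignored. We therefore count how often each input is repeated, instead of counting inputs. Where no input is repeated $p$ times, the free $E_\infty$ algebra agrees with the free commutative algebra. Cohen's calculation of the homology of free $E_n$ algebras \cite{Cohen} then shows that all other obstructions lie above the dimension of $X$. Part (2) adapts an argument of Campos--Petersen--Robert-Nicoud--Wierstra \cite{CPRW} from characteristic zero.

For $n=1$ our bound exceeds Anick's by one, and we prove it optimal only when $c$ and $p$ are odd. We do not treat $c\le n$. When $c<n$, the operation $P^0$ on $H^c$ is part of the $E_n$ structure and obstructs commutativity. When $c=n=1$, surfaces of genus at least two are not formal at any prime \cite{prop}.

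Section \ref{model} constructs the candidate commutative model. Section \ref{multi} introduces multidegrees and proves the two estimates just described, and Section \ref{compare} combines them to prove part (1). Section \ref{formal} contains part (2) and the proof of Mandell's conjecture. Section \ref{skeleta} shows that the range cannot be enlarged.

\setcounter{section}{-1}

\section{Conventions and Definitions}\label{conv}

Here we fix notation and state the results on operads that we quote.

The ground ring $R$ is a principal ideal domain. Complexes have upper grading, and $|a|$ is the degree of $a$. Operads have lower grading, so an operation of degree $h$ lowers degrees by $h$. A complex is \emph{free} if it consists of free $R$-modules. Free complexes are cofibrant.

As in \cite{Young}, all algebras are augmented. We identify them with their augmentation ideals, so operads have no operations of arity zero and cochains are reduced. Commutative means graded commutative. An \emph{$E_n$ algebra} is an algebra over $\E_n$, and $\E_1$ is the associative operad. The complex $\E(r)$ is a free resolution of $R$ over $R[\Sigma_r]$, and commutative algebras are $\E$-algebras through $\E\to\Com$. An \emph{equivalence} is a zig-zag of quasi-isomorphisms. An $\E$-algebra is \emph{$E_n$ formal} if it is equivalent as an $E_n$ algebra to its cohomology ring, regarded as a commutative algebra. A weak equivalence of $\Sigma$-cofibrant operads identifies their homotopy categories of algebras \cite{Fressebook}.

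We use cooperads $\C$ with $\C(0)=0$ and $\C(1)=R$, in which each $\C(r)$ is a bounded complex of finitely generated projective $R[\Sigma_r]$-modules. The cobar construction $\Omega\C$ is a cofibrant operad, generated by the $\C(r)$, $r\ge2$, with degrees lowered by one. An $\Omega\C$-algebra $A$ has a bar construction
\[
B_\C A=\bigoplus_{r\ge1}\C(r)\otimes_{\Sigma_r}A^{\otimes r},
\]
which is a differential graded $\C$-coalgebra. Such a coalgebra $C$ has a cobar construction $\Omega_\C C$, which is a quasi-free $\Omega\C$-algebra on $C$. Algebra maps $\Omega_\C C\to A'$ correspond to \emph{twisting morphisms}. These are degree zero maps $f\colon C\to A'$ with
\[
df=fd+\kappa(f),
\]
where $\kappa(f)$ applies the reduced coproduct, then $f$ to each factor, and then the corresponding generating operation. The \emph{linear term} of a twisting morphism $B_\C A\to A'$ is its restriction to $A$.

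We need the following standard facts; see \cite{FresseCyl} and \cite{BM}.
\begin{enumerate}
\item[(F1)] If $A$ is free as a complex, then $\Omega_\C B_\C A\to A$ is a cofibrant resolution. Hence every morphism $A\to A'$ in the homotopy category is represented by a twisting morphism $B_\C A\to A'$, whose linear term may be changed by any chain homotopy. The morphism is an equivalence exactly when its linear term is a quasi-isomorphism.
\item[(F2)] Let $V\to A$ be a quasi-isomorphism of complexes, where $V$ is free and $A$ is an $\Omega\C$-algebra. Then $V$ has an $\Omega\C$-algebra structure for which this map is the linear term of a twisting morphism $B_\C V\to A$.
\item[(F3)] Let $C'\subset C''$ be differential graded coalgebras such that $C''/C'$ is free and the reduced coproduct of $C''$ involves only $C'$. The obstruction to extending a twisting morphism $C'\to A$ over $C''$ lies in $H^1\Hom(C''/C',A)$.
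\item[(F4)] Homotopic operad maps $\Omega\C\to\E$ give equivalent $\Omega\C$-algebra structures on an $\E$-algebra, by an equivalence that induces the identity of the underlying complex in the derived category.
\end{enumerate}

Let $\C_n=\Lambda^{-n}\E_n^\vee$ be the $n$-fold operadic desuspension of the dual of $\E_n$. Each $\C_n(r)$ is a finite free complex over $R[\Sigma_r]$.

\begin{thm}[Fresse \cite{FresseEn}]\label{fresse}
There is a weak equivalence of operads $\Omega\C_n\to\E_n$.
\end{thm}

We may therefore treat $E_n$ algebras as $\Omega\C_n$-algebras, and we write $B_n$ for $B_{\C_n}$. For a graded free module $Z$ of finite rank, the definition of $\C_n$ gives
\begin{equation}\label{dual}
\bigl(\C_n(r)\otimes_{\Sigma_r}Z^{\otimes r}\bigr)^\vee\cong\Sigma^n\bigl(\E_n(r)\otimes_{\Sigma_r}(\Sigma^{-n}Z^\vee)^{\otimes r}\bigr).
\end{equation}
Since $\C_n(r)$ lies in degrees at most $n(r-1)$, we have
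\begin{equation}\label{degree}
|\gamma\otimes a_1\otimes\cdots\otimes a_r|\ \ge\ n+\sum_{j}(|a_j|-n)\qquad\text{for }\gamma\in\C_n(r).
\end{equation}

The next statement is the part of Cohen's calculation that we use. It is written in lower grading.

\begin{thm}[Cohen \cite{Cohen}]\label{cohen}
Let $n\ge2$, and work over a field of characteristic $q\ne2$. The homology of a free $\E_n$-algebra on generators of positive degree is spanned by graded commutative products of classes of the following form: a generator, or an iterated bracket of generators, to which a possibly empty sequence of unary operations has been applied. The bracket is a graded Lie bracket of degree $n-1$. The unary operations $Q^s,\beta Q^s,\xi,\zeta$ occur only for $q>0$ and have arity $q$. They take a class of degree $j$ to a class of degree at least $qj$, and at least $qj+q-2$ if $j$ is odd.
\end{thm}

The following notation is in force through Section \ref{formal}.

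\begin{assume*}
We fix $1\le n<c$ and put $m=c-n$. We fix a prime $p$ such that all smaller primes are invertible in $R$, and an integer $d\le D=D_n(c,p)$. Finally, $V$ is a finitely generated free complex concentrated in degrees $c,\dots,d$, and $A$ is an $\E$-algebra with a quasi-isomorphism of complexes $\iota\colon V\to A$.
\end{assume*}

The cochains of a $(c-1)$-connected finite complex of dimension at most $d$ are an example of such an $A$. In both cases of the definition of $D$ one checks that
\begin{equation}\label{anickrange}
d\le D\le p(c-1)+1 .
\end{equation}

\section{The Commutative Model of an $E_\infty$ Algebra}\label{model}

In this section we associate a commutative algebra $A_\com$ to $A$, using only operations of arity less than $p$. Here and in Section \ref{multi} we assume $p\ge3$. In particular $2$ is invertible, so free commutative algebras on free modules are free over $R$.

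Let $\Lc$ be the subcooperad of the Koszul dual of $\Com$ consisting of the arities $r<p$. The module $\Lc(r)$ lies in degree $r-1$ and, up to sign, is dual to the arity $r$ part of the Lie operad. It is projective over $R[\Sigma_r]$ because $r!$ is invertible. Put $\K=\Omega\Lc$.

The map $\K\to\Com$ is surjective. It is a quasi-isomorphism in arities $r<p$, because $\Com$ is Koszul over any ring \cite{FressePart}. In arity $r\ge p$, every tree contributing to $\K(r)$ has at least two vertices, so $\K(r)$ lies in degrees at most $r-3$. Since $\K$ is cofibrant, we may fix a lift $\K\to\E$ of the map to $\Com$.

This makes $A$ a $\K$-algebra. Transfer the structure to $V$ by (F2), and put
\[
W=B_\Lc V=\bigoplus_{1\le r<p}\Lc(r)\otimes_{\Sigma_r}V^{\otimes r},\qquad N=\Omega_\Lc W=(\K(W),\partial).
\]
The complex $W$ is finitely generated and free, and lies in degrees at least $c$. We have a quasi-isomorphism of $\K$-algebras $N\to A$ that restricts to $\iota$ on the subcomplex $V\subset N$. Extending $N$ along $\K\to\E\to\Com$ gives quasi-free algebras
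\[
M=(\E(W),\partial),\qquad S=(\Com(W),\partial),
\]
and maps of $\E$-algebras
\[
A\xleftarrow{\ \phi\ }M\xrightarrow{\ \pi\ }S,\qquad \phi|_V=\iota .
\]
In general neither map is a quasi-isomorphism, even in low degrees, because $M$ contains freely adjoined Steenrod operations.

\begin{lem}\label{range}
The inclusion $V\to S$ induces an isomorphism on $H^i$ for $i\le d$, and $H^{d+1}S$ is a free module.
\end{lem}

\begin{proof}
The inclusion $V\to N$ is a quasi-isomorphism by (F1). Let $K$ be the kernel of the surjection $N\to S$, and let $F^rK$ be its part of word length at least $r$ in $W$. This is a decreasing filtration by subcomplexes.

For $r<p$, the quotient $F^rK/F^{r+1}K$ is $\ker(\K(r)\to R)\otimes_{\Sigma_r}W^{\otimes r}$, which is acyclic. Hence $F^pK\to K$ is a quasi-isomorphism. An element of word length $r\ge p$ has degree at least
\[
rc-(r-3)\ge p(c-1)+3\ge d+2,
\]
by \eqref{anickrange}. So $H^iK=0$ for $i\le d+1$, and $H^{d+2}K$ is a submodule of a free module. Since $H^{d+1}N=0$, the long exact sequence gives both assertions.
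\end{proof}

The module $S^{d+1}/\partial S^d$ is an extension of a submodule of $S^{d+2}$ by $H^{d+1}S$, so it is free. Choose a splitting $S^{d+1}=\partial S^d\oplus P$. Then $J=P\oplus S^{>d+1}$ is a differential ideal.

\begin{defn}
The \emph{commutative model} of $A$ is $A_\com=S/J$.
\end{defn}

The algebra $A_\com$ is finitely generated and free over $R$. It has the cohomology of $S$ in degrees at most $d$ and no cohomology above, so $V\to A_\com$ is a quasi-isomorphism. It is built from the $\K$-algebra $V$ alone.

\section{Multidegrees in the Bar Construction}\label{multi}

We now filter $M$, $S$ and $B_nS$. We show that $\pi$ is a quasi-isomorphism on the initial part of the filtration, and that the rest of $B_nS$ lies too high to produce obstructions.

Call the \emph{odd case} the case where $n\ge2$ and $m$ is odd. In the odd case, Smith normal form for $V^c\to V^{c+1}$ gives a decomposition of complexes
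\[
V=V_0\oplus V_1\oplus\cdots\oplus V_b .
\]
Here $V_0$ lies in degrees at least $c+1$. For $i\ge1$, the complex $V_i$ has a basis consisting of one element $x_i$ of degree $c$ and at most one element $y_i$ of degree $c+1$. In this case we put $m'=m+1$. In all other cases we put $V_0=V$, $b=0$ and $m'=m$.

Complete the $x_i$ and $y_i$ to a basis of $V$ by a homogeneous basis of $V_0$, and call these basis elements \emph{letters}. As modules, $W$, $M$, $S$ and $B_nS$ are graded by the multiset of letters that occur in an element. Fix a basis of $W$ that is homogeneous for this grading and contains the letters. Its nonzero monomials form a basis of $S$.

\begin{defn}
The \emph{multidegree} of a multiset of letters is $(\mu_1,\dots,\mu_b,\omega)$. Here $\mu_i$ is the number of letters from $V_i$. The \emph{weight} $\omega$ counts $m'$ for each letter from $V_0$ and $m$ for each other letter. A multidegree is \emph{small} if $\omega<pm'$ and $\mu_i<p$ for all $i$.
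\end{defn}

We order multidegrees coordinatewise. Anything below a small multidegree is small. Every letter $v$ satisfies $|v|\ge n+\omega(v)$.

The differentials of $M$, $S$ and $B_nS$ increase neither the multidegree nor the number of letters. Indeed, only two kinds of term change the letters. The differential of $V$ preserves each summand $V_i$. A generator of $\K$ of arity $j\ge2$ replaces $j$ letters, of total weight at least $2m\ge m'$, by a combination of single letters of degree at least $jc-(j-2)\ge c+2$. These letters lie in $V_0$ and have weight $m'$.

Write $M_\alpha$ and $S_\alpha$ for the subcomplexes spanned by the elements of multidegree at most $\alpha$. The operations of $\E$ add multidegrees.

\begin{lem}\label{small}
If $\alpha$ is small, then $\pi\colon M_\alpha\to S_\alpha$ is a surjective quasi-isomorphism.
\end{lem}

\begin{proof}
Surjectivity is clear. Every letter has positive weight, so only finitely many monomials in the basis of $W$ occur. Filter by word length in $W$, and then by the total degree of the factors from $W$. These filtrations are finite, and on the associated graded only the differential of $\E$ remains. There $\pi$ is a direct sum, over monomials $w_1^{\lambda_1}\cdots w_k^{\lambda_k}$ with distinct $w_j$, of the maps
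\[
\E(r)\otimes_{\Sigma_\lambda}R^\pm\longrightarrow R\otimes_{\Sigma_\lambda}R^\pm .
\]
Here $r=\sum\lambda_j$, and $\Sigma_\lambda=\prod\Sigma_{\lambda_j}$ acts on $R^\pm$ by the Koszul signs.

Suppose that some $\lambda_j\ge p$. If $w_j$ contains a letter from $V_i$ with $i\ge1$, then the monomial has $\mu_i\ge p$. Otherwise $w_j$ has weight at least $m'$, and the monomial has $\omega\ge pm'$. Both contradict smallness. So the order of $\Sigma_\lambda$ is invertible in $R$, and each of the maps above is a quasi-isomorphism.
\end{proof}

For basis monomials $s_1,\dots,s_r$ of $S$, let $G(s_1,\dots,s_r)$ be the summand of $\C_n(r)\otimes_{\Sigma_r}S^{\otimes r}$ spanned by the tensors $\gamma\otimes s_1\otimes\cdots\otimes s_r$. We give it the differential coming from $\C_n(r)$ alone. It is a finitely generated free complex.

\begin{lem}\label{large}
If the total multidegree of $s_1,\dots,s_r$ is not small, then $G=G(s_1,\dots,s_r)$ is homotopy equivalent to a finitely generated free complex in degrees at least $D$.
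\end{lem}

\begin{proof}
Let $s$ be a basis monomial with letters $v_1,\dots,v_\ell$. Since $\Lc(j)$ lies in degree $j-1$, we have $|s|\ge\sum|v_k|-(\ell-1)$, that is,
\begin{equation}\label{letters}
|s|-n\ \ge\ \sum_k(|v_k|-n)+(\ell-1)(n-1).
\end{equation}
In particular $|s|-n\ge\omega(s)$. If the total weight is at least $pm'$, then \eqref{degree} shows that $G$ itself lies in degrees at least $pm'+n\ge D$.

It remains to treat the odd case when $\mu_i\ge p$ for some $i$. Write $x=x_i$ and $\mu=\mu_i$, and define the \emph{excess} of a basis monomial by
\[
e(s)=|s|-n-(m+1)\mu(s).
\]
The letter $x$ has excess $-1$, and every other letter has excess at least $0$.

We claim that $e(s)\ge0$ for every basis monomial $s\ne x$. If $s$ has $\ell$ letters, of which $j$ are equal to $x$, then \eqref{letters} gives $e(s)\ge(\ell-1)(n-1)-j$. This is nonnegative if $j<\ell$. It is also nonnegative if $j=\ell\ge2$ and $n\ge3$. If $n=2$, then $c$ is odd and the case $j=\ell\ge2$ does not occur. For $x^2=0$ in $S$, and $\Lc(k)\otimes_{\Sigma_k}x^{\otimes k}=0$ for $2\le k<p$, because the free Lie algebra on one even generator is abelian. This proves the claim.

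By Smith normal form, it suffices to show that $H^k(G\otimes F)=0$ for $k<D$, whenever $F$ is a residue field of $R$ or its field of fractions. The characteristic $q$ of $F$ is $0$ or at least $p$.

By \eqref{dual}, the dual of $G\otimes F$ is the $n$-fold suspension of a summand of a free $\E_n$-algebra. This algebra has a generator $z_s$ of lower degree $|s|-n>0$ for each distinct monomial $s$ among the $s_j$. Put $\mu(z_s)=\mu(s)$ and extend $\mu$ additively. Since $D-n=p(m+1)-2$, we must show that a nonzero homology class $u$ with $\mu(u)\ge p$ has lower degree
\[
\deg u\ge p(m+1)-2 .
\]
We may take $u$ to be one of the products in Theorem \ref{cohen}. Put $e(u)=\deg u-(m+1)\mu(u)$. Then $e(z_x)=-1$, and all other generators have $e\ge0$.

An iterated bracket of $\ell\ge2$ generators, of which $j$ are equal to $z_x$, has $e\ge(\ell-1)(n-1)-j$. As before, this is nonnegative unless $n=2$ and $j=\ell$. In that case the bracket vanishes, because $m$ is odd and so $[z_x,z_x]=0$. The unary operations multiply $\mu$ by $q$ and the degree by at least $q$, so they preserve the condition $e\ge0$.

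Thus every factor of $u$ has $e\ge0$, except for $z_x$ and the classes obtained from $z_x$ by unary operations. Since $m$ is odd, a class of the latter kind has degree at least $qm+q-2\ge p(m+1)-2$, so we are done if one occurs in $u$. Otherwise, $z_x$ occurs at most once as a factor, because it has odd degree and $q\neq2$. Then $e(u)\ge-1$, and $\deg u\ge p(m+1)-1$.
\end{proof}

\section{The Commutative Model as an $E_n$ Algebra}\label{compare}

We are now ready to compare $A$ with its commutative model. The prime $p$ is again arbitrary. When $p=2$, we define $A_\com$ to be $V$ with the zero product. We state the theorem and its consequences first.

\begin{thm}\label{main}
For any choices made in its construction, $A_\com$ is equivalent to $A$ as an $E_n$ algebra.
\end{thm}

\begin{cor}\label{primes}
Let $X$ be an $n$-connected finite complex of dimension $d$. Let $N_0$ be the product of the primes that are at most $(d-n+1)/2$ if $n\ge2$, and at most $d-2$ if $n=1$. Then $S^*(X,\Z[1/N_0])$ is equivalent as an $E_n$ algebra to a commutative algebra.
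\end{cor}

\begin{proof}
Take $c=n+1$, and let $p$ be the least prime not dividing $N_0$. Then $D_n(c,p)$ is $2p+n-2$ for $n\ge2$ and $p+1$ for $n=1$. In both cases it is at least $d$.
\end{proof}

The case $n=2$ gives the statement about Hopf algebras sought in \cite{Young}.

\begin{cor}
Let $c\ge3$, and let $X$ be a $(c-1)$-connected finite complex of dimension at most $D_2(c,p)$. The bar construction of $S^*(X,R)$, with the Gerstenhaber--Voronov product, is equivalent as a Hopf algebra to a commutative Hopf algebra.
\end{cor}

\begin{proof}
The action of $\E_2$ on cochains factors through a weak equivalence to the brace operad $\mathcal S_2$ \cite{BF}. By Theorem \ref{main}, some cofibrant $\mathcal S_2$ algebra maps by quasi-isomorphisms to $S^*(X,R)$ and to its commutative model. All three algebras are flat over $R$, so the bar construction takes these maps to quasi-isomorphisms of Hopf algebras. The bar construction of a commutative algebra has the shuffle product, which is commutative.
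\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By (F2), there is an $\Omega\C_n$-algebra $V_A$, with underlying complex $V$, that is equivalent to $A$. By \eqref{degree}, its generating operations of arity $r\ge2$ take values in degrees at least $rm+n+1$. If $p=2$, then $D=2m+n$. All these operations then vanish, so $V_A=A_\com$.

Now let $p\ge3$, and put $C=B_nS$. The part of $C$ with a given number of letters has finite rank, and the part with one letter is $V$. The reduced coproduct of an element involves only elements with fewer letters. Each term of the differential lowers the number of letters, or preserves it and lowers the arity, or preserves both. In the last case the term comes either from $S$ or from $\C_n$.

Let $C^\sm\subset C$ be spanned by the elements of small multidegree. It is a differential graded subcoalgebra. Let $\tau\colon C\to S$ be the universal twisting morphism, that is, the projection onto arity one.

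We first construct a twisting morphism $g\colon C^\sm\to M$ such that $\pi g=\tau$, such that $g$ is the inclusion on $V$, and such that $g$ takes elements of multidegree $\alpha$ into $M_\alpha$. Choose a homogeneous basis of $C^\sm$. Order it by the number of letters, then by arity, and then by decreasing degree.

Let $a$ be a basis element of multidegree $\alpha$ with at least two letters, and suppose that $g$ has been defined on the earlier ones. Then
\[
z=g(da)+\kappa(g)(a)
\]
is defined, and it is a cocycle since $g$ satisfies the twisting equation so far. It lies in $M_\alpha$, because the differential does not increase multidegrees and operations add them. Also $\pi z=\partial\tau(a)$, and $\tau(a)\in S_\alpha$. By Lemma \ref{small}, there is an element $g(a)\in M_\alpha$ with $\partial g(a)=z$ and $\pi g(a)=\tau(a)$. This completes the induction.

We next extend the twisting morphism $\phi g\colon C^\sm\to A$ over $C$. Adjoin the remaining summands $G(s_1,\dots,s_r)$ to $C^\sm$ one at a time. Order them by the number of letters, then by $r$, and then by decreasing $\sum|s_j|$. Only finitely many summands have a given number of letters, so this exhausts $C$ in a sequence of steps.

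Each step satisfies the hypotheses of (F3), with quotient complex $G=G(s_1,\dots,s_r)$. By Lemma \ref{large}, $G$ is homotopy equivalent to a finitely generated free complex in degrees at least $d$. Since $H^kA=0$ for $k>d$, we have $H^1\Hom(G,A)=0$. So there is no obstruction, and we obtain a twisting morphism $B_nS\to A$ that restricts to $\iota$ on $V$.

Finally we pass from $S$ to $A_\com$. Compose with the equivalence between $A$ and $V_A$. By (F1), the result is represented by a twisting morphism $f\colon B_nS\to V_A$ whose restriction to $V$ is a quasi-isomorphism.

The kernel of the surjection $B_nS\to B_nA_\com$ is spanned by tensors with a factor in $J\subset S^{>d}$. Since $S$ lies in degrees greater than $n$, these tensors have degree greater than $d$ by \eqref{degree}. But $V_A$ vanishes in degrees greater than $d$. Therefore $f$ descends to a twisting morphism $B_nA_\com\to V_A$. Its linear term is a quasi-isomorphism, because $V\to A_\com$ and $f|_V$ are. By (F1), $A_\com$ is equivalent to $V_A$, and hence to $A$.
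\end{proof}

\begin{ex}
The first case that is not reached by counting inputs is $n=2$, $c=3$, $p=3$, where $D=6$. Take $R=\F_3$ and let $V$ be the cohomology of $A$. The transferred $E_2$ structure may contain a ternary operation taking classes $x_1,x_2,x_3$ of degree $3$ to a class of degree $6$.

If the $x_i$ are distinct letters, or only two of them coincide, then the multidegree is small, and Lemma \ref{small} supplies the comparison. If all three equal $x$, then $G(x,x,x)$ is dual, up to a double suspension, to the arity $3$ part of the free $E_2$ algebra on a class $z$ of degree $1$. The homology of this part is spanned by $\zeta z$ and $\xi z$, in degrees $4$ and $5$. So $G(x,x,x)$ has cohomology in degrees $6$ and $7$, and the first possible obstruction lies in $H^7A$. This is the degree of $P^1x$.
\end{ex}

\section{Uniqueness and Formality}\label{formal}

Here we show that the commutative model depends only on the underlying associative algebra, and we deduce the second half of Mandell's conjecture. The induction in the proof below is the one in \cite{CPRW}. We include it because we need it over $R$, in arities less than $p$.

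\begin{thm}\label{unique}
Let $A_0$ and $A_1$ be $\E$-algebras whose underlying complexes are quasi-isomorphic to $V$. If they are equivalent as associative algebras, then they are equivalent as $E_n$ algebras. In particular, $A$ is $E_n$ formal if and only if it is formal as an associative algebra.
\end{thm}

\begin{proof}
If $p=2$, both algebras are equivalent to $V$ with the zero product. Let $p\ge3$. Choose quasi-isomorphisms $V\to A_0$ and $V\to A_1$ that correspond under the given equivalence, and use them to transfer the two $\K$-algebra structures to $V$. By Theorem \ref{main}, it suffices to show that the two resulting coalgebras $W$ are isomorphic, by an isomorphism that is the identity on $V$. For then the same algebra $A_\com$ is a commutative model of both $A_0$ and $A_1$.

Let $Z=\Sigma^{-1}V^\vee$. Let $T$ be the tensor algebra on $Z$ modulo words of length at least $p$, and let $L\subset T$ be the Lie subalgebra generated by $Z$. Dually, the two $\K$-structures are differentials $\partial_0,\partial_1$ on $L$ with the same linear part. We extend them to $T$ as derivations.

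Let $\mathcal A$ be the cobar construction on the arities less than $p$ of the Koszul dual of the associative operad. The standard maps $\mathcal A\to\K\to\E$ and $\mathcal A\to\E_1\to\E$ lift the same map to $\Com$, so they are homotopic. By (F4) and (F1), the two $\mathcal A$-algebra structures on $V$ are related by a twisting morphism with linear term the identity. Dually, $\partial_0$ and $\partial_1$ are conjugate by an automorphism of $T$ with linear part the identity. We must find such an automorphism of $L$.

Let $F^j$ denote the derivations that raise word length by at least $j$, so that $F^{p-1}=0$. Since $(p-1)!$ is invertible, the exponential is a bijection from the degree zero derivations in $F^1$ to the automorphisms with linear part the identity. Thus $\partial_0=e^{-\ad a}\partial_1$ for some derivation $a\in F^1$ of $T$.

Suppose that $\theta=\partial_0-\partial_1$ lies in $F^j$, where $j\ge1$. We have
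\[
\theta=\frac{1-e^{-\ad a}}{\ad a}\,[\partial_1,a].
\]
The operator on the right is the identity plus an operator that raises filtration. So $[\partial_1,a]\equiv\theta$ modulo $F^{j+1}$.

The Poincar\'e--Birkhoff--Witt symmetrization is an isomorphism in word lengths less than $p$. It gives a projection $\epsilon$ from the words of positive length onto $L$. This projection preserves word length and commutes with the derivations of $L$, including the inner ones. Let $a'$ be the derivation of $L$ that agrees with $\epsilon a$ on $Z$. Induction on the length of brackets shows that $a'=\epsilon a$ on all of $L$. Therefore, on $Z$,
\[
[\partial_1,a']=\epsilon[\partial_1,a]\equiv\epsilon\theta=\theta\pmod{F^{j+1}}.
\]
It follows that $e^{-\ad a'}\partial_1\equiv\partial_0$ modulo $F^{j+1}$. Replace $\partial_1$ by this conjugate, which is still conjugate to $\partial_0$ in $T$. After finitely many steps we reach $\partial_1=\partial_0$.

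The last assertion is the case where $A_1$ is the cohomology ring of $A_0=A$.
\end{proof}

\begin{cor}
Mandell's conjecture holds for every $n\ge1$.
\end{cor}

\begin{proof}
The first half is Corollary \ref{primes}. Let $X$ be an $n$-connected, rationally formal finite complex. Choose a multiple $N_1$ of $N_0$ such that the reduced cohomology $V$ of $X$ over $R=\Z[1/N_1]$ is free. Transfer the associative structure of $S^*(X,R)$ to an $A_\infty$ structure on $V$.

Rational formality gives a twisting morphism from $B_1(V\otimes\Q)$ to the rational cohomology ring, with invertible linear term. Its component of arity $r$ takes values in degrees at least $rn+1$, so only finitely many components are nonzero. After inverting finitely many more primes, these components and the inverse of the linear term are defined over $R$. The twisting equation holds over $R$ because it holds over $\Q$. So $S^*(X,R)$ is formal as an associative algebra, and Theorem \ref{unique} shows that it is $E_n$ formal.
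\end{proof}

\section{Skeleta of $K(\Z,c)$ as $E_n$ Algebras}\label{skeleta}

In this last section $R=\F_p$, and we show that the dimension bound cannot be improved. Give $K(\Z,c)$ a CW structure of finite type whose cells, apart from the base point, have dimension at least $c$. As before, $m=c-n\ge1$.

\begin{thm}\label{sharp}
Suppose that $n\ge2$, or that $n=1$ and both $c$ and $p$ are odd. Let $X$ be the skeleton of $K(\Z,c)$ of dimension $D_n(c,p)+1$. Then $S^*(X,\F_p)$ is not equivalent as an $E_n$ algebra to a commutative algebra.
\end{thm}

\begin{proof}
Suppose first that $n\ge2$, and that $m$ is odd or $p=2$. Then $D_n(c,p)+1=p(m+1)+n-1$. On a cocycle $x$ of degree $c$, consider Cohen's top operation $\xi x$ \cite{Cohen}. It is obtained by applying to $x^{\otimes p}$ an element of $\E_n(p)$ of degree $(n-1)(p-1)>0$. So it is an invariant of $E_n$ algebras, and it vanishes in every commutative algebra.

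On the cochains of a space, $\xi x$ is a unit multiple of $P^{(m+1)/2}x$ if $p$ is odd, and it is $\Sq^{m+1}x$ if $p=2$. Since $2\le m+1\le c$, this operation is nonzero on the fundamental class of $K(\Z,c)$. Its value has degree $p(m+1)+n-1=\dim X$, so it remains nonzero on $X$.

In the remaining cases $p$ is odd, $m$ is even, and $\dim X=pm+n+1$. The bar construction takes $E_j$ algebras to $E_{j-1}$ algebras and preserves equivalences \cite[Section 5.2]{HA}. It takes a commutative algebra to a commutative algebra, with the shuffle product. By the Eilenberg--Moore theorem, it takes the cochains of a simply connected space of finite type to the cochains of its loop space.

Suppose that $S^*(X,\F_p)$ were equivalent as an $E_n$ algebra to a commutative algebra. Applying the bar construction $n-1$ times, we would find that $S^*(\Omega^{n-1}X,\F_p)$ is equivalent as an associative algebra to a commutative algebra $A'$. The cohomology of the bar construction of $A'$ is then isomorphic, as a coalgebra, to the dual of the Pontryagin algebra $H_*(\Omega^nX,\F_p)$.

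Let $w\in A'$ represent a nonzero class in the bottom degree $m+1$. This degree is odd, so $w^2=0$. Hence the word $[w|\cdots|w]$ of length $p$ is a cocycle in the bar construction, and its reduced coproduct with $p$ factors is $[w]^{\otimes p}$. The class of $[w]$ is nonzero, since suspension is an isomorphism in the bottom degree. So a class $z\in H_m(\Omega^nX,\F_p)$ that pairs nontrivially with $[w]$ has $z^p\ne0$.

On the other hand, $\Omega^nX\to K(\Z,m)$ is a $(pm+1)$-connected loop map, so it is an isomorphism on $H_{pm}$. The Pontryagin algebra of $K(\Z,m)$ has divided powers, so the image of $z^p$ is $p!\,\gamma_p(z)=0$. This is a contradiction.
\end{proof}

The bound is also attained by familiar manifolds.

\begin{ex}
Let $p$ be odd. Then $S^*(\mathbb HP^j,\F_p)$ is $E_3$ formal if and only if $p>2j$.

To see this, let $x$ be the generator of degree $4$. Since $\F_p[x]$ is a free associative algebra, there is a twisting morphism from $B_1\F_p[x]$ to the transferred model of the cochains that takes $x$ to $x$. By \eqref{degree}, it descends to $\F_p[x]/(x^{j+1})$. So the cochains are formal as an associative algebra for every $p$.

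If $p>2j$, then $4j\le2p+1=D_3(4,p)$, and Theorem \ref{unique} gives $E_3$ formality. If $p<2j$, then $P^1x=\pm2x^{(p+1)/2}\ne0$. On classes of degree $4$, the operation $P^1$ is a unit multiple of the top operation of $\E_3$, so the cochains have no commutative model as an $E_3$ algebra.
\end{ex}

\end{document}
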